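\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{mainthm}{Theorem}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\pr}{\mathsf{p}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\unit}{\mathbf{1}}
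\newcommand{\lact}{\triangleright}
\newcommand{\sk}{\operatorname{Sk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Ind}{\operatorname{Ind}}

\begin{document}

\title{Finiteness of skein modules with line defects for all reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the skein module of a closed 3-manifold with line defects is finite dimensional for every reductive group, every quantum parameter that is not a root of unity, and every braided module category with a generator and finite dimensional morphism spaces. This includes inner and outer quantum symmetric pairs. Among defects with finite quantum moment map, the condition on morphism spaces is also necessary. For manifolds with boundary, we show that internal skein modules with such defects are holonomic of finite length, and we prove two conjectures of Jordan and Romaidis.
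\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The skein module of a closed oriented 3-manifold has infinitely many generators and relations, and Witten's finiteness conjecture asserts that it is nevertheless finite dimensional for generic $q$. Chen, Jordan and Romaidis \cite{CJR} recently extended skein theory to 3-manifolds containing a link labelled by a braided module category, and asked when finiteness survives.

Their main examples come from quantum symmetric pairs. They prove finiteness for the pair $(\SL_2,T)$, and more generally for inner pairs with $G=\mathbf{G}_m,\SL_2,\GL_2$. For other groups their result \cite[Corollary 5.8]{CJR} is conditional on a holonomicity property of knot complements. In all cases $q$ is generic and the parameters of the pair are specializable at $q=1$. We remove these restrictions.

\begin{mainthm}[Section \ref{subsec:QSP}]\label{thm:QSP}
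Let $G$ be any connected reductive group and suppose that $q$ is not a root of unity. Let $L$ be a link in a closed oriented 3-manifold $M$. Label each component of $L$ by a quantum symmetric pair for $G$, inner or outer, with any parameters at which its universal $K$-matrix is defined. Then the defect skein module of $(M,L)$ is finite dimensional.
\end{mainthm}

The proof uses almost nothing about symmetric pairs. In the rest of the introduction we state the general criterion behind it, give its counterpart for manifolds with boundary, and compare with earlier work.

\subsection{A finiteness criterion for line defects}

Let $\A=\Rep_q(\widetilde G)$, where $\widetilde G$ is either $G$ or its extension by a diagram involution. The extension is needed for outer pairs.

\begin{definition}
A \emph{defect} is a balanced braided $\A$-module category $\M$ with a \emph{generator}, that is, an object $m$ such that every object is a retract of $V\lact m$ for some $V\in\A$. It is \emph{Hom-finite} if all its morphism spaces are finite dimensional.
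\end{definition}

The generator plays the role of the progenerator $\unit_\M$ of \cite{CJR}. It determines a quantum moment map $\mathcal{O}_q(\widetilde G)\to\underline{\End}(m)$, which is called \emph{finite} if the target is a finitely generated module over the source. Question 1 of \cite{CJR} asks which labels guarantee finite dimensional skein modules. The following theorem answers it for links, among defects with finite moment map.

\begin{mainthm}[Sections \ref{subsec:proofs} and \ref{subsec:converse}]\label{thm:criterion}
Suppose that $q$ is not a root of unity. For a defect $\M$ the following are equivalent.
\begin{enumerate}
\item $\M$ is Hom-finite.
\item The quantum moment map is finite, and $\sk_{(\A,\M)}(M,L)$ is finite dimensional for every link $L$ in every closed oriented 3-manifold $M$.
\item The quantum moment map is finite, and $\sk_{(\A,\M)}(\mathbb S^2\times\mathbb S^1,L_0)$ is finite dimensional, where $L_0$ consists of two oppositely oriented fibres $\{\mathrm{pt}\}\times\mathbb S^1$.
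\end{enumerate}
Finite dimensionality also holds when the components of $L$ carry different Hom-finite defects.
\end{mainthm}

No semisimplicity is assumed, and no classical limit is taken.

\subsection{Holonomicity}

Let $N$ be a compact connected oriented 3-manifold with non-empty boundary, and let $g$ be the sum of the genera of its boundary components. Place one gate on each boundary component. The internal skein algebra $A$ of the boundary has Gelfand--Kirillov dimension $2g\dim G$. We call an $A$-module \emph{holonomic} if it is finitely generated and is either zero or of Gelfand--Kirillov dimension $g\dim G$. Remark \ref{rem:lattice} compares this with the definition by supports at $q=1$.

\begin{mainthm}[Section \ref{subsec:proofs}]\label{thm:holonomic}
Suppose that $q$ is not a root of unity, and let $L$ be a possibly empty link in the interior of $N$, labelled by Hom-finite defects.
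\begin{enumerate}
\item Every non-zero equivariant $A$-module has Gelfand--Kirillov dimension at least $g\dim G$.
\item The internal skein module of $(N,L)$ is holonomic, and has finite length as an equivariant $A$-module.
\item The ordinary defect skein module of $(N,L)$ has finite length over the skein algebra of $\partial N$. In particular it is finitely generated.
\end{enumerate}
\end{mainthm}

When $N$ is a solid torus and $L$ is its core, (2) extends \cite[Theorem 3]{CJR} from symmetric pairs at generic $q$ to all Hom-finite defects. When $L$ is empty, holonomicity and finite generation were proved in \cite{JR} for $G=\mathbf G_m,\SL_2,\GL_2$ and generic $q$. Conjecture 1 of \cite{JR} extends those statements to non-roots of unity, and Conjecture 2 is the Bernstein inequality (1) for $\mathcal D_q(\SL_2)$ and $\mathcal D_q(\GL_2)$. Theorem \ref{thm:holonomic} proves both, for every reductive group.

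\subsection{Relation to recent developments and outlook}

Without defects, Gunningham, Jordan and Safronov \cite{GJS} treated closed manifolds for all $G$ by deformation quantization. As explained in \cite{Bel,GS}, their result concerns an $\hbar$-adic completion of the skein module. The generic Kauffman bracket case was settled in \cite{BD,JR}.

The work closest to ours in method is that of Belletti \cite{Bel}. He bounds the dimension of the Kauffman bracket skein module of a closed manifold at every non-root of unity, by playing interpolating ``vacuum operators'' against the growth of a handlebody module. He also announces a sequel in higher rank. Our Proposition \ref{prop:handle} is a version of this mechanism for internal skeins and a single 2-handle. We claim no priority for the mechanism, or for the case of closed manifolds without defects. The main new ingredients here are the growth estimate for a defect (Sections \ref{sec:annulus} and \ref{sec:defects}) and the Bernstein inequality (Proposition \ref{prop:bernstein}).

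Several other ideas are borrowed. The pairing of Lemma \ref{lem:haar} is an internal form of the Yang--Mills measure of \cite{BFK}. The last step of Proposition \ref{prop:bernstein} is Joseph's argument for the Weyl algebra, as abstracted in \cite{Bav}. Trace functions come from \cite{EK,ES}, and in the untwisted case their injectivity is proved in \cite{Bal}. The freeness argument of Lemma \ref{lem:free} adapts Baumann's proof \cite{Bau} of the Joseph--Letzter theorem. Section \ref{sec:defects} is modelled on minimal $K$-types and projective functors for Harish-Chandra bimodules \cite{BG,VY}, although it uses no results from that theory.

We do not classify the finite labels whose moment map is not finite (see Section \ref{subsec:sharp}). We also do not know whether the link in Theorem \ref{thm:criterion}(3) can be replaced by a knot.

\subsubsection*{Conventions}
\begin{itemize}
\item The field $\kk$ has characteristic zero. We take it to be algebraically closed, which is harmless because skein modules commute with field extension.
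\item $G$ is connected reductive, with maximal torus $T$, weight lattice $\Lambda$, dominant weights $\Lambda^+$, simple roots $\alpha_i$ and Weyl group $\mathsf W$. The group $\Gamma=\langle\sigma\rangle$ has order $1$ or $2$ and acts by diagram automorphisms. We put $\widetilde G=G\rtimes\Gamma$ and $\widetilde T=T\rtimes\Gamma$.
\item The quantum group is defined using a positive definite $\mathsf W\rtimes\Gamma$-invariant form on $\Lambda$ with values in $\frac1d\Z$, and an element $q^{1/d}\in\kk^\times$ that is not a root of unity. This includes generic $q$.
\item Sums indexed by objects of $\A$ run over simple objects. The letter $C$ denotes a constant independent of $n\geq1$, which may change from line to line.
\end{itemize}

\section{Prerequisites}

In this section we fix notation and list the standard facts that we use.

\subsection{Quantum groups}

Let $U$ be the quantum group of $G$, let $\widetilde U=U\rtimes\Gamma$, and let $\A$ be the semisimple ribbon category of finite dimensional Type I $\widetilde U$-modules. We allow the ribbon structure to be twisted by a $\Gamma$-invariant central element $\zeta\in G$ with $\zeta^2=1$, so as to include the Kauffman bracket. The group $\widetilde T$ acts on each object, compatibly with tensor products. For $\nu\in\Lambda$, define $q^\nu\in T$ by $\mu(q^\nu)=q^{(\mu,\nu)}$.

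Let $V_\lambda$ be the simple $U$-module of highest weight $\lambda$, and put $I_\lambda=\Ind_U^{\widetilde U}V_\lambda$. Every simple object is a summand of some $I_\lambda$. The \emph{degree} $|V|$ of $V$ is the largest norm of one of its weights. Thus $|V\otimes W|\le|V|+|W|$, and $|V|=0$ exactly when $U$ acts trivially. By Weyl's dimension formula,
\begin{equation}\label{eq:D}
D(n):=\sum_{|\lambda|\le n}(\dim V_\lambda)^2\asymp n^{\dim G},\qquad \sum_{|X|\le n}(\dim X)^2=|\Gamma|\,D(n).
\end{equation}
Put $Z=K_0(\A)\otimes\kk$. We write $z(u)$ for the character of $z\in Z$ at $u\in\widetilde T$. We use the following facts; see \cite{Lus}, and \cite[\S5.1]{Kas} for the basis in (Q3).
\begin{enumerate}
\item[(Q1)] The braiding is $c=\mathrm{flip}\circ R$, where $R=q^{(\mathrm{wt},\mathrm{wt})}(1+\sum_{\beta>0}\Theta_\beta)$. Here $\Theta_\beta$ raises weights by $\beta$ in the first factor and lowers them by $\beta$ in the second. A suitably oriented loop coloured by $V_\mu$ around a strand coloured by $V_\lambda$ acts by the scalar $\mathrm{ch}_{V_\mu}(\zeta q^{2\lambda+2\rho})$.
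\item[(Q2)] The characters on $\widetilde T$ are the classical ones, because $\Gamma$ permutes canonical bases. Hence every regular class function on $\widetilde G$ restricts to the character of an element of $Z$.
\item[(Q3)] Taking the coefficient of the highest weight vector of $V_\mu$ identifies $\Hom_U(V_{\mu'},W\otimes V_\mu)$ with the space of $w\in W[\mu'-\mu]$ killed by all $E_i^{\langle\mu,\alpha_i^\vee\rangle+1}$. Moreover $W$ has a weight basis $\mathbf B$, with functions $\varepsilon_i:\mathbf B\to\N$, such that $\ker E_i^{j+1}$ is spanned by $\{w\in\mathbf B:\varepsilon_i(w)\le j\}$ for all $i,j$.
\end{enumerate}

\subsection{Internal skein modules}

We refer to \cite[\S3]{CJR} for defect skein modules. They are unchanged by completing $\M$ under direct sums and retracts, and we always assume this has been done. Recall that a skein in the cylinder $\mathbb D_*\times I$ around a segment of the defect evaluates to a morphism of $\M$.

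Suppose that $\partial N$ carries $k$ disjoint disks, called \emph{gates}. The internal skein module \cite{GJS,JR,CJR} is
\[
S(N,L)=\bigoplus_{V_1,\dots,V_k}V_1\otimes\dots\otimes V_k\otimes\sk(N,L;V_1,\dots,V_k).
\]
It is spanned by \emph{stated skeins}. These are skeins with legs on the gates, together with a vector (the state) in the tensor product of the colours of the legs. A coupon next to a gate may be absorbed into the state. The algebra $\widetilde U^{\otimes k}$ acts on states, and the invariants form the ordinary skein module $\sk(N,L)$.

A \emph{gated surface} $\Sigma$ is obtained by attaching $b$ bands to $k$ disks, each of which has a marked boundary interval. The marked intervals give gates on $\partial\Sigma\times I$, and $A_\Sigma=S(\Sigma\times I)$ is an algebra under stacking. By \cite[Theorem 5.14]{BZBJa} and \cite[Theorem 3.2]{JR},
\begin{equation}\label{eq:PW}
A_\Sigma=\bigoplus_{X_1,\dots,X_b}\ \bigotimes_{j=1}^b X_j\otimes X_j^*,
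\end{equation}
where a summand consists of the stated skeins with one arc, coloured $X_j$, along the $j$th band. Let $A_\Sigma^n$ be the part where all $|X_j|\le n$. This is an algebra filtration. It computes Gelfand--Kirillov dimension, because each $\lambda\in\Lambda^+$ is a sum of $O(|\lambda|)$ elements of a fixed finite set. An $A_\Sigma$-module is \emph{equivariant} if it is a sum of finite dimensional Type I $\widetilde U^{\otimes k}$-modules and the action map is $\widetilde U^{\otimes k}$-linear.

If every component of $\partial N$ has a gate, then the complement $\Sigma_N\subset\partial N$ of the open gates is a gated surface. Inserting skeins in a collar of the boundary makes $S(N,L)$ an equivariant $A_{\Sigma_N}$-module.

\subsection{The annular category}\label{subsec:annular}

Let $\T$ be the skein category of the annulus. It has the same objects as $\A$, and
\[
\T(V,W)=\bigoplus_X\Hom_\A(X\otimes V,W\otimes X).
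\]
We draw morphisms on a vertical cylinder seen from outside. The skein $[\Phi]$ attached to $\Phi:X\otimes V\to W\otimes X$ is obtained by joining the two $X$-legs around the cylinder. A \emph{$\T$-module} is a linear functor from $\T$ to vector spaces. These correspond to equivariant $\mathcal O_q(\widetilde G)$-modules \cite{BZBJb}.

For $z\in Z$, let $z^{V'|V''}\in\T(V'\otimes V'',V'\otimes V'')$ be the horizontal $z$-coloured loop passing under $V'$ and over $V''$. The \emph{outer} loops $z^+=z^{\unit|V}$ and the \emph{inner} loops $z^-=z^{V|\unit}$ are natural endomorphisms of the identity functor. Bending a leg upwards along the outer wall gives
\begin{equation}\label{eq:bend}
\T(V,W)\cong\T(\unit,V^*\otimes W),
\end{equation}
and this isomorphism commutes with inner loops.

Let $\M$ be a defect with generator $m$. Filling the hole of the annulus by the defect gives a functor $\T\to\M$, $V\mapsto V\lact m$. Write $z_x\in\End(x)$ for the natural endomorphism given by a $z$-coloured meridian around $x\in\M$. The functor sends $z^{V'|V''}$ to $1_{V'}\lact z_{V''\lact m}$.

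The moment map is finite exactly when the $\T$-module $V\mapsto\M(m,V\lact m)$ is finitely generated. Equivalently, there is a morphism $\iota:m\to V_0\lact m$ such that
\begin{equation}\label{eq:iota}
\T(V_0,V)\longrightarrow\M(m,V\lact m),\qquad f\longmapsto f\circ\iota,
\end{equation}
is surjective for all $V$.

\section{Growth of internal skein modules}\label{sec:growth}

In this section we show that attaching a 2-handle lowers the growth exponent of an internal skein module by $\dim G$. The same two lemmas then give the Bernstein inequality.

\subsection{Interpolation and orthogonality}

\begin{lem}\label{lem:kirby}
There are elements $z_n\in Z$, which are combinations of objects of degree at most $Cn$, with the following property. A $z_n$-coloured loop around a strand coloured by $V$, with $|V|\le n$, acts as the projection onto the degree zero part of $V$.
\end{lem}
\begin{proof}
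Let $\xi_1,\dots,\xi_s$ be a basis of $\Lambda$. Choose $C'$ so that $|d(\xi_i,\nu-2\rho)|\le C'n$ whenever $|\nu|\le 2n+|2\rho|$. Consider the function
\[
f(t)=\prod_{i=1}^s\ \prod_{0<|j|\le C'n}\frac{\xi_i(tq^{-2\rho})-q^{j/d}}{1-q^{j/d}}
\]
on $T$. Then $f(q^{2\rho})=1$, and $f(q^\nu)=0$ for every other $\nu\in\Lambda$ with $|\nu|\le2n+|2\rho|$. For dominant $\lambda$ and $w\in\mathsf W$, the equality $w(\lambda+\rho)=\rho$ forces $w=1$ and $\lambda=0$. So $f'=\sum_w f\circ w$ satisfies $f'(q^{2\lambda+2\rho})=\delta_{\lambda,0}$ for $|\lambda|\le n$.

The exponents of $f'$ have norm at most $Cn$. Therefore $f'(\zeta t)=\sum_{|\mu|\le Cn}a_\mu\,\mathrm{ch}_{V_\mu}(t)$. Put $z_n=|\Gamma|^{-1}\sum a_\mu[I_\mu]$. The claim follows from (Q1), since the condition on $\lambda$ is invariant under $\Gamma$ and under duality.
\end{proof}

\begin{lem}\label{lem:haar}
Let $A=A_\Sigma$ for a gated surface with $b$ bands, and let $\pr:A\to A^0$ be the projection given by \eqref{eq:PW}. Then $A^0$ is central, it is isomorphic to the algebra of functions on $\Gamma^b$, and $\pr$ is $A^0$-linear. For each primitive idempotent $e\in A^0$ we have $\dim eA^n=D(n)^b$, and the pairing $(x,y)\mapsto\pr(xy)\in\kk e$ on $eA^n$ is non-degenerate.
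\end{lem}
\begin{proof}
The braiding with an object of degree zero is the flip. Hence $A^0$ is central. Regard each factor of \eqref{eq:PW} as matrix coefficients on $\widetilde U=\bigoplus_\gamma U\gamma$. Then $A^0$ acts by multiplication by functions of the $\gamma$'s. The coefficients of degree at most $n$ supported on one $U\gamma$ form a space of dimension $D(n)$. This proves everything but non-degeneracy.

Let $\mathsf h:A\to\kk$ be the projection onto the summand with all colours $\unit$. Let $x$ and $y$ have colours $(X_j)$ and $(Y_j)$. To compute $\mathsf h(xy)$, insert in the $j$th band the projection of $X_j\otimes Y_j$ onto its invariants. This vanishes unless $Y_j\cong X_j^*$. In that case it is a non-zero multiple of a cap followed by a cup.

After cutting the bands at these points, we are left with a tangle over each disk. In it, the legs of $x$ run by a braid to the caps, and the legs of $y$ do the same at a lower level. The resulting pairing of states is a product of evaluations composed with an invertible map on each side, so it is non-degenerate.

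Thus $\mathsf h(xy)$ is non-degenerate on $A^n$. The subspaces $eA^n$ are mutually orthogonal, so it is non-degenerate on each of them. Finally, $\mathsf h=\mathsf h\circ\pr$.
\end{proof}

\subsection{Attaching a 2-handle}

\begin{definition}
Let $(S_n)_{n\geq 0}$ be an increasing exhaustive filtration of $S(N,L)$ by finite dimensional $\widetilde U^{\otimes k}$-submodules. It is \emph{admissible} if every framed loop, or framed arc between gates, in the boundary collar has a constant $C$ with the following property: inserting it with colour $X$ and any state maps $S_n$ into $S_{n+C|X|}$, for all $X$ and $n$. We say that $S(N,L)$ has \emph{growth at most $a$} if it has an admissible filtration with $\dim S_n\le Cn^a$.
\end{definition}

\begin{prop}\label{prop:handle}
Let $N'$ be obtained from $N$ by attaching a 2-handle along a curve $\alpha$ disjoint from the gates. Suppose that every component of $\partial N'$ has a gate. If $S(N,L)$ has growth at most $a$, then $S(N',L)$ has growth at most $a-\dim G$.
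\end{prop}
\begin{proof}
The map $\pi:S(N,L)\to S(N',L)$ is surjective, because skeins can be pushed off the cocore of the handle. Curves in the collar of $\partial N'$ can also be pushed off the handle. So an admissible filtration $(S_n)$ gives an admissible filtration $(\pi S_n)$.

There is an embedded arc $\beta\subset\Sigma_N$, with ends on the marked intervals, that crosses $\alpha$ exactly once. Indeed, if $\alpha$ separates its component of $\partial N$, then there is a gate on each side of it. Otherwise $\beta$ can start and end at the same gate. A neighbourhood of $\beta$ and of the marked intervals at its ends is a gated surface $\Sigma$ with one band.

Let $\alpha(z_{2n})$ be the loop $\alpha$ coloured by $z_{2n}$. We claim that
\begin{equation}\label{eq:vacuum}
\pi\big(f\cdot\alpha(z_{2n})\cdot x\big)=\pi\big(\pr(f)\cdot x\big)\qquad\text{for } f\in A_\Sigma^{2n},\ x\in S(N,L).
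\end{equation}
In $N'$ the loop bounds a disk, made of the core of the handle and an annulus running outwards through the collar. This disk is compatible with the framing of the loop. It misses $x$ and $L$, and it meets $f$ in its single strand along $\beta$. So \eqref{eq:vacuum} follows from Lemma \ref{lem:kirby}.

By Lemma \ref{lem:haar}, there are $f_i,f_i'\in A_\Sigma^n$, for $1\le i\le D(n)$, with $\pr(f_if_j')=\delta_{ij}1$. To find them, take dual bases in each $eA^n_\Sigma$ and sum over $e$. Choose $x_l\in S_n$ whose images form a basis of $\pi S_n$. The elements $y_{jl}=f_j'\cdot\alpha(z_{2n})\cdot x_l$ lie in $S_{Cn}$, and \eqref{eq:vacuum} gives $\pi(f_iy_{jl})=\delta_{ij}\pi(x_l)$. They are therefore linearly independent, so
\[
D(n)\dim\pi S_n\le\dim S_{Cn}.
\]
We conclude by \eqref{eq:D}.
\end{proof}

\subsection{The Bernstein inequality}

\begin{prop}\label{prop:bernstein}
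Let $\Sigma$ be a gated surface with $b$ bands and a marked interval on every boundary circle, and put $A=A_\Sigma$. There is a constant $C$, depending only on $\Sigma$ and $\A$, such that
\[
\dim A^{Cn}P_0\ge D(n)^{b/2}
\]
for every non-zero finite dimensional $U^{\otimes k}$-stable subspace $P_0$ of an equivariant $A$-module.
\end{prop}
\begin{proof}
Let $\pr_j:A\to A$ be the operation of adding a $z_{2n}$-coloured loop around the $j$th band. By Lemma \ref{lem:kirby}, $\pr=\pr_1\cdots\pr_b$ on $A^{2n}$. We claim that
\begin{equation}\label{eq:two-sided}
\pr_j(K)\subset A^{C_1n}KA^{C_1n}
\end{equation}
for every $U^{\otimes k}$-stable subspace $K\subset A$, with $C_1$ independent of $K$ and $n$.

Represent $a\in K$ by a skein in $\Sigma\times[\frac13,\frac23]$ that avoids $\partial\Sigma\times I$ except at the gates. The added loop is $\partial(\beta\times[\frac14,\frac34])$, where $\beta$ is the cocore arc of the band, shortened slightly at both ends. Slide the ends of $\beta$ along $\partial\Sigma$ until they are next to marked intervals. The loop now consists of an arc above $a$, an arc below $a$, and two vertical segments next to the gates.

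Push the vertical segments into the gates and absorb them into the state. This uses two coevaluations, and braidings of the loop's colour with the legs of $a$. The braidings act on the state of $a$ through $U^{\otimes k}$. So $\pr_j(a)$ is a sum of products $a'a''a'''$, with $a''\in K$ and with $a',a'''$ stated arcs along $\beta$ whose colours have degree at most $Cn$. The arc $\beta$ crosses each band a fixed number of times, which proves \eqref{eq:two-sided}.

The right side of \eqref{eq:two-sided} is again $U^{\otimes k}$-stable, so we may iterate. Put $C_2=bC_1+1$. Choose a primitive idempotent $e\in A^0$ with $eP_0\ne0$, and set
\[
K=\{a\in eA^n: aA^{C_2n}P_0=0\}.
\]
This subspace is $U^{\otimes k}$-stable. If it contained some $a\neq0$, then Lemma \ref{lem:haar} would give $a'\in eA^n$ with $\pr(a'a)=e$. Then $e\in A^{C_2n}KA^{C_2n}$, and so $eP_0=0$, a contradiction.

Thus $eA^n$ embeds in $\Hom_\kk(A^{C_2n}P_0,A^{(C_2+1)n}P_0)$. It follows that $D(n)^b\le(\dim A^{(C_2+1)n}P_0)^2$.
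\end{proof}

\section{Modules over the annular category}\label{sec:annulus}

In this section we study $\T$ by representing its morphisms as functions on $\widetilde T$. Defects do not appear until Section \ref{sec:defects}.

\subsection{Trace functions}

For a $U$-linear map $\Phi:X\otimes V\to W\otimes X$, with $X\in\A$, and for $u\in\widetilde T$, put
\[
\widehat\Phi(u)=\operatorname{tr}_X\big(\Phi\circ(u\otimes1)\big)\in\Hom_\kk(V,W).
\]
The trace is the ordinary partial trace of vector spaces. Since $u$ acts monoidally and commutes with the morphisms of $\A$, this defines a functor $f\mapsto\widehat f(u)$ from $\T$ to vector spaces. It agrees with the forgetful functor on $\A$. We also have $\widehat\Phi(tut^{-1})=t\widehat\Phi(u)t^{-1}$ for $t\in T$.

The trace function of $z^{V'|V''}$, for $z=[X]$, is $\operatorname{tr}_X(R_{X,V''}R_{V',X}^{-1}u)$. The action of $u$ preserves heights of weights. So by (Q1), on $V'[\nu']\otimes V''[\nu'']$ we have
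\begin{equation}\label{eq:loop}
\widehat{z^{V'|V''}}(u)=z(q^{\nu''-\nu'}u)+(\text{terms that strictly raise $\nu'$ and strictly lower $\nu''$}).
\end{equation}
In particular, $\widehat{z^\pm}(u)$ acts on the weight space of weight $\nu$ by the scalar $z(q^{\pm\nu}u)$.

For $\gamma\in\Gamma$, let $1_\gamma\in Z$ be the degree zero idempotent whose character is the indicator function of $T\gamma$. Its inner and outer loops agree. Hence $\T$ splits into factors $\T_\gamma=1_\gamma\T$, and we put $Z_\gamma=1_\gamma Z=\T_\gamma(\unit,\unit)$. From now on we fix $\gamma$ and write
\[
\bar\nu=\tfrac12(\nu+\gamma\nu),\qquad T_0=(T^\gamma)^\circ,\qquad r=\dim T_0.
\]
The restriction of a weight $\nu$ to $T_0$ determines $\bar\nu$, and conversely. For $u\in T\gamma$ we have $u^2\in T$ and $(q^\nu u)^2=q^{2\bar\nu}u^2$. By (Q2), each $X\in\A$ has a monic polynomial $\Pi_X(s)$ over $Z_\gamma$ whose value at $u\in T\gamma$ is $\det(s-u^2|X)$.

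\begin{lem}\label{lem:free}
\leavevmode
\begin{enumerate}
\item A morphism of $\T_\gamma$ is determined by its trace function on $T_0\gamma$.
\item $Z_\gamma$ is a finitely generated domain. Let $Z_0\subset Z_\gamma$ be a polynomial subalgebra over which $Z_\gamma$ is finite. Then $\kk[T_0\gamma]$ and all $\T_\gamma(\unit,W)$ are finitely generated projective $Z_0$-modules.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Put $\cP(V,W)=\bigoplus_X\Hom_U(X\otimes V,W\otimes X)$, so that $\T(V,W)=\cP(V,W)^\Gamma$. When $|\Gamma|=2$, a simple $X$ restricts either to $V_\mu\oplus V_{\sigma\mu}$ with $\mu\ne\sigma\mu$, or to $V_\mu$ with $\mu=\sigma\mu$. In the second case there are two such $X$, with opposite actions of $\sigma$. Take matrix blocks in the first case, and half-sums and half-differences in the second. This gives
\[
\cP(V,W)=\bigoplus_{\gamma}\cP_\gamma(V,W),\qquad \cP_\gamma(V,W)=\bigoplus_{\mu\in\Lambda^+}\Hom_U(V_{\gamma\mu}\otimes V,W\otimes V_\mu),
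\]
where the trace functions from $\cP_\gamma$ vanish off $T\gamma$. For $\Phi$ in the $\mu$th summand,
\[
\widehat\Phi(\gamma t)=\mu(t)\langle\Phi\rangle+\sum_{\mu'<\mu}\mu'(t)\Phi_{\mu'}.
\]
Here $\langle\Phi\rangle:V\to W$ is the matrix entry of $\Phi$ between the highest weight vectors $v_{\gamma\mu}$ and $v_\mu$.

Suppose that $\langle\Phi\rangle=0$. The subspace $v_{\gamma\mu}\otimes V$ generates the source under the negative Borel subalgebra. So the image of $\Phi$ lies in $W\otimes V_\mu'$, where $V_\mu'$ is the sum of the lower weight spaces. This subspace contains no non-zero highest weight vector, so $\Phi=0$.

It follows that $\Phi\mapsto\widehat\Phi$ is injective, and that $\T_\gamma=\cP_\gamma^\Gamma$. Every element of $T\gamma$ is $T$-conjugate to an element of $T_0\gamma$, which proves (1).

(2) Under pointwise multiplication, $\cP_\gamma(\unit,W)$ is a module over the domain $\cP_\gamma(\unit,\unit)\subset\kk[T\gamma]$. By (Q3), it has a basis with leading terms $\mu(t)w$. The basis is indexed by the pairs $(w,\mu)\in\mathbf B\times\Lambda$ such that
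\begin{equation}\label{eq:index}
\gamma\mu-\mu=\mathrm{wt}(w),\qquad\langle\mu,\alpha_i^\vee\rangle\ge\varepsilon_i(w)\ \text{ for all }i.
\end{equation}

Let $\kappa_1,\dots,\kappa_a\in\Lambda$ be positive multiples of the sums of fundamental weights over the $\gamma$-orbits. Let $\kappa_{a+1},\dots,\kappa_r$ be a basis of the weights in $\Lambda^\gamma$ that are orthogonal to all roots. Together they span a sublattice of finite index in $\Lambda^\gamma$. Fix $w$ and a coset of this sublattice. The solutions of \eqref{eq:index} in the coset, if there are any, form a translate of the monoid
\[
\N\kappa_1+\dots+\N\kappa_a+\Z\kappa_{a+1}+\dots+\Z\kappa_r.
\]

Let $\phi_j\in\cP_\gamma(\unit,\unit)$ be the basis element with leading term $\kappa_j(t)$. It is invertible for $j>a$. Leading terms multiply, and only finitely many dominant weights lie below a given one. Hence $\cP_\gamma(\unit,W)$ is free of finite rank over the regular ring $\kk[\phi_1,\dots,\phi_a,\phi_{a+1}^{\pm1},\dots,\phi_r^{\pm1}]$.

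In particular, $\cP_\gamma(\unit,\unit)$ is a finitely generated domain, and $\cP_\gamma(\unit,W)$ is a maximal Cohen--Macaulay module over it. This domain is finite over its ring of invariants $Z_\gamma$, and hence over $Z_0$. By the Auslander--Buchsbaum formula, $\cP_\gamma(\unit,W)$ is projective over $Z_0$. So is its direct summand $\T_\gamma(\unit,W)$.

Finally, $\kk[T_0\gamma]$ contains $Z_\gamma$ by (1). It is finite over $Z_\gamma$, because the function $\mu(t)^2=\mu((t\gamma)^2)$ of $t\in T_0$ is a root of $\Pi_X$ whenever $\mu$ is a weight of $X$. Being a regular domain, it is also projective over $Z_0$.
\end{proof}

\subsection{Minimal types}

If $|\Gamma|=2$, choose an orthogonal rational basis of the $(-1)$-eigenspace of $\sigma$. Cut $\Lambda^+$ according to the weak signs of the pairings with this basis. This covers $\Lambda^+$ by finitely many finitely generated monoids, and we choose a finite generating set $\Omega$ for each. If $\Gamma$ is trivial, we use a single generating set of $\Lambda^+$. Writing $\nu^-=\nu-\sigma\nu$, we have
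\begin{equation}\label{eq:orthant}
(\varpi^-,\varpi'^-)\ge0\qquad\text{for $\varpi,\varpi'$ in the same $\Omega$.}
\end{equation}

\begin{definition}
A weight $\lambda$ is \emph{reduced} if, for one of the sets $\Omega$,
\begin{equation}\label{eq:reduced}
\lambda=\sum_{\varpi\in\Omega}b_\varpi\varpi+\sum_{\varpi\in\Omega}a_\varpi(\varpi+\gamma\varpi),\qquad b_\varpi\in\{0,1\},\ a_\varpi\in\N.
\end{equation}
We fix one such expression for each reduced $\lambda$. A \emph{step} of $\lambda$ is the sum of the weights $\varpi+\gamma\varpi$ over a subset of $\{\varpi:a_\varpi>0\}$. The step given by the whole set is denoted $\omega_\lambda$.
\end{definition}

Only finitely many weights occur as steps. For reduced $\lambda$, the difference $\lambda-\gamma\lambda$ is bounded. Hence there are at most $Cn^r$ reduced weights with $|\bar\lambda|\le n$.

\begin{lem}\label{lem:minimal}
Let $\fa\subset Z_\gamma$ be an ideal of finite codimension. There is a finite set $\cF\subset\kk^\times$ with the following property. Let $\cS$ be a $\T_\gamma$-module with finite dimensional values, killed by the inner loops from $\fa$. Suppose that $\cS(V)\ne0$ for some $V$ with $|V|\le n$. Then there is a reduced $\lambda$ such that:
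\begin{enumerate}
\item $|\bar\lambda|\le n$ and $\cS(I_\lambda)\ne0$;
\item for every step $\omega$ of $\lambda$, some character $\chi$ of $Z_\gamma$ occurs in the action of the outer loops on $\cS(I_\lambda)$, and $\chi(\Pi_{I_\omega})$ has a root in $q^{4(\omega,\lambda)}\cF$.
\end{enumerate}
\end{lem}
\begin{proof}
\emph{Two Cayley--Hamilton identities.} Let $\tau_X=[\mathrm{id}_{X\otimes X}]\in\T_\gamma(X,X)$ be the strand that winds once around the cylinder. It is invertible, and its trace function is $u|_X$. On the weight space $X[\mu]$, the element $(q^{\pm\mu}u)^2$ acts by $q^{\pm2(\bar\mu,\mu)}\mu(u^2)$. So \eqref{eq:loop} and Lemma \ref{lem:free}(1) give
\begin{equation}\label{eq:CH}
\prod_{\mu}\Pi_X^\pm\big(q^{\pm2(\bar\mu,\mu)}\tau_X^2\big)=0.
\end{equation}
The product runs over the weights of $X$, and the coefficients of $\Pi_X^\pm$ act by outer or inner loops according to the sign.

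Adding a vertical $Y$-strand under everything defines an endofunctor $V\mapsto V\otimes Y$ of $\T_\gamma$, which preserves outer loops. Adding it over everything defines another, which preserves inner loops. Let $J^+$ and $J^-$ be the respective images of $\tau_X$. Then $J^\pm$ satisfies \eqref{eq:CH} with the corresponding sign. The trace functions of $J^+$ and $J^-$ are $(u\otimes1)R$ and $(u\otimes1)R_{21}^{-1}$. Hence
\begin{equation}\label{eq:JJ}
J^+=J^-\circ c_{Y,X}c_{X,Y}.
\end{equation}

\emph{Choice of $\lambda$.} Choose $\lambda\in\Lambda^+$ with $\cS(I_\lambda)\neq0$ and with $|\bar\lambda|$ minimal. Then $|\bar\lambda|\le n$. Suppose that $\lambda=\omega+\eta$ with $\omega$ and $\eta$ dominant, and take $X=I_\omega$, $Y=I_\eta$. Then
\[
X\otimes Y=\bigoplus_{\delta\in\Gamma}Q_\delta,\qquad Q_\delta=\bigoplus_{\delta'\in\Gamma}(\delta'\delta\otimes V_\omega)\otimes(\delta'\otimes V_\eta)\cong\Ind(V_{\delta\omega}\otimes V_\eta).
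\]
For $\delta\in\{1,\gamma\}$, the object $Q_\delta$ is the sum of $I_{\delta\omega+\eta}$ and of objects $I_{\lambda'}$ with $\lambda'<\delta\omega+\eta$. For such $\lambda'$, the difference $\bar\lambda-\bar\lambda'$ is a non-zero non-negative combination of simple roots, and $\bar\lambda'$ is dominant. So $|\bar\lambda'|<|\bar\lambda|$, and minimality gives $\cS(Q_\delta)=\cS(I_{\delta\omega+\eta})$.

The trace functions show that $J^\pm$ carries $Q_\delta$ isomorphically to $Q_{\gamma\delta}$. Thus $\cS(I_{\gamma\omega+\eta})\ne0$, and we may replace $\lambda$ by $\gamma\omega+\eta$ without changing $\bar\lambda$. Write $\lambda$ as a sum of elements of one $\Omega$, and use this move to replace $2\varpi$ by $\varpi+\gamma\varpi$ as often as possible. We arrive at a reduced $\lambda$ satisfying (1).

\emph{Comparison of eigenvalues.} Now let $\omega$ be a step of this $\lambda$, so that $\gamma\omega=\omega$ and $\eta=\lambda-\omega$ is dominant. Let $Q$ be the sum of the $Q_\delta$ with $\delta\in\{1,\gamma\}$. The space $\cS(Q)$ consists of one or two copies of $\cS(I_\lambda)$, and it is preserved by $J^\pm$. The double braiding acts on it by $q^{2(\omega,\eta)}$. So by \eqref{eq:JJ}, we have $J^+=q^{2(\omega,\eta)}J^-$ on $\cS(Q)$.

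Take a common eigenvector of $J^-$, the outer loops and the inner loops, with eigenvalues $j\ne0$, $\chi$ and $\chi'$. By \eqref{eq:CH}, there are weights $\mu,\mu'$ of $X$ such that
\[
q^{-2(\bar\mu',\mu')}j^2\ \text{ is a root of }\chi'(\Pi_X),\qquad q^{2(\bar\mu,\mu)}q^{4(\omega,\lambda-\omega)}j^2\ \text{ is a root of }\chi(\Pi_X).
\]
There are finitely many steps $\omega$, and finitely many characters $\chi'$ killing $\fa$. The first statement therefore puts $j^2$ in a finite set depending only on $\fa$. The second statement then gives (2).
\end{proof}

\subsection{Multiplicities}

For $V=V_1\otimes V_2\otimes V_3$, the loops $z^{V_1|V_2\otimes V_3}$ and $z^{V_1\otimes V_2|V_3}$ give two commuting actions of $Z_\gamma$ on $\T_\gamma(\unit,V)$. Let $\chi_u$ denote the character $z\mapsto z(u)$.

\begin{lem}\label{lem:mult}
Let $\fa\subset Z_\gamma$ be an ideal of finite codimension. There is a finite list $u_1,\dots,u_l\in T_0\gamma$, independent of $V_1,V_2,V_3$, with the following property. The joint generalized $(\chi,\chi')$-eigenspace of these two actions on $\T_\gamma(\unit,V)/\fa\T_\gamma(\unit,V)$ has dimension at most
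\[
\sum\dim V_1[\nu_1]\,\dim V_2[\nu_2]\,\dim V_3[\nu_3].
\]
The sum runs over all $(i,\nu_1,\nu_2,\nu_3)$ with $\bar\nu_1+\bar\nu_2+\bar\nu_3=0$, $\chi=\chi_{q^{\nu_2+\nu_3-\nu_1}u_i}$ and $\chi'=\chi_{q^{\nu_3-\nu_1-\nu_2}u_i}$.
\end{lem}
\begin{proof}
Choose $Z_0$ as in Lemma \ref{lem:free}. Trace functions embed $P=\T_\gamma(\unit,V)$ in $P'=V^{T_0}\otimes\kk[T_0\gamma]$. Both are finitely generated projective $Z_0$-modules. The algebra $Z_\gamma\otimes Z_\gamma$ acts $Z_0$-linearly on both, compatibly with the embedding. So the characteristic polynomial of any of its elements on $P$ divides the one on $P'$.

Reduce modulo a maximal ideal $\fm\subset Z_0$, and use an element that separates the finitely many characters that occur. We find that each character has multiplicity in $P/\fm P$ at most its multiplicity in $P'/\fm P'$.

A composition series of $\kk[T_0\gamma]/\fm\kk[T_0\gamma]$ filters $P'/\fm P'$ by copies of $V^{T_0}$. On each copy the loops act by their trace functions at a point $u\in T_0\gamma$. By \eqref{eq:loop}, both actions are triangular with respect to the height of $\nu_1-\nu_3$, and their diagonal entries are the characters in the statement.

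Finally, $P/\fa P$ is a quotient of $P/(\fa\cap Z_0)P$. A composition series of $Z_0/(\fa\cap Z_0)$ filters the latter by modules $P/\fm P$. We list all the resulting points $u$, with repetitions.
\end{proof}

\section{Hom-finite defects}\label{sec:defects}

Let $\M$ be a Hom-finite defect with generator $m$. We show that a solid torus with core labelled by $\M$ obeys the same growth bound as a solid torus without defect.

The meridians $1_\gamma$ split $\M$ into a direct sum of defects, and both propositions below may be proved one summand at a time. So we assume that $\T$ acts through $\T_\gamma$. The ideal $\fa=\{z\in Z_\gamma:z_m=0\}$ has finite codimension. Let $\cF$ be the set attached to it by Lemma \ref{lem:minimal}.

\subsection{The quantum moment map}

\begin{prop}\label{prop:qmm}
The quantum moment map of a Hom-finite defect is finite.
\end{prop}
\begin{proof}
The $\T_\gamma$-module $V\mapsto\M(m,V\lact m)$ is killed by the inner loops from $\fa$. It is also killed by the outer ones, since $z_{V\lact m}\circ f=f\circ z_m$. Let $\cS$ be its quotient by the submodule generated by its values on simple objects of degree at most $n_0$. It suffices to show that $\cS=0$ for large $n_0$.

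Otherwise, Lemma \ref{lem:minimal} gives a reduced $\lambda$ with $\cS(I_\lambda)\ne0$, and hence $|\lambda|>n_0$. Only finitely many characters $\chi$ kill $\fa$. So for each step $\omega$ of $\lambda$, the number $q^{4(\omega,\lambda)}$ lies in a finite set independent of $n_0$. As $q$ is not a root of unity, $(\omega,\lambda)$ is bounded.

By \eqref{eq:reduced}, $\lambda$ lies within bounded distance of the span of its steps. There are finitely many possible sets of steps, and the form is positive definite. So $|\lambda|$ is bounded independently of $n_0$, which is a contradiction for large $n_0$.
\end{proof}

\subsection{The solid torus}

We first count the weights that are close to being extremal.

\begin{lem}\label{lem:weights}
For every $C_0$ there is a $C$ with the following property. Let $\lambda$ be reduced and put $\omega=\omega_\lambda$. Counted with multiplicity, $I_\lambda$ has at most $C$ weights $\nu$ such that $(\bar\mu,\nu)\ge(\omega,\lambda)-C_0$ for some weight $\mu$ of $I_\omega$.
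\end{lem}
\begin{proof}
The vector $\bar\mu$ lies in the convex hull of the $\mathsf W\rtimes\Gamma$-orbit of $\omega$, and this group preserves the multiplicities of $I_\lambda$. So it suffices to count the weights $\nu$ of $V_{\lambda'}$, for $\lambda'\in\{\lambda,\sigma\lambda\}$, with $(\omega,\nu)\ge(\omega,\lambda)-C_0$.

If there is such a weight, then $\lambda-\lambda'$ is bounded. For $\gamma=\sigma$ this holds for every reduced weight. For $\gamma=1$ and $\lambda'=\sigma\lambda$, we have $(\omega,\nu)\le(\omega,\sigma\lambda)$, so \eqref{eq:orthant} gives
\[
C_0\ge(\omega,\lambda^-)=\tfrac12(\omega^-,\lambda^-)\ge2\sum_\varpi a_\varpi|\varpi^-|^2.
\]
This bounds $a_\varpi$ whenever $\varpi^-\neq0$, and hence bounds $\lambda^-$.

Consequently $(\omega,\lambda'-\nu)$ is bounded. If a simple root $\alpha_i$ is orthogonal to $\omega$, then it is orthogonal to the second sum in \eqref{eq:reduced}, so $\langle\lambda',\alpha_i^\vee\rangle$ is bounded too.

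Let $\mathfrak l$ be the Levi subalgebra generated by these roots, and let $\mathfrak u^-$ be the corresponding negative nilradical. The classical module $V_{\lambda'}$ is obtained by applying $\mathcal U(\mathfrak u^-)$ to the simple $\mathfrak l$-module of highest weight $\lambda'$. That $\mathfrak l$-module has bounded dimension. Each root of $\mathfrak u^-$ lowers the pairing with $\omega$ by at least $1/d$. So only monomials of bounded degree in $\mathcal U(\mathfrak u^-)$ contribute.
\end{proof}

A morphism $x\to X\lact x$ in $\M$ closes up to a skein in $\mathbb D_*\times\mathbb S^1$ with one boundary leg coloured $X$. Let $\ell_n(X)$ be the span of the closures of all morphisms $V\lact m\to X\lact V\lact m$, where $V$ is any object with $|V|\le n$.

\begin{prop}\label{prop:torus}
For a Hom-finite defect, $\sum_{|X|\le n}\dim X\cdot\dim\ell_n(X)\le Cn^{\dim G}$.
\end{prop}
\begin{proof}
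For reduced $\lambda$, call a character $\chi$ of $Z_\gamma$ \emph{$\lambda$-extremal} if $\chi(\Pi_{I_{\omega_\lambda}})$ has a root in $q^{4(\omega_\lambda,\lambda)}\cF$. The meridians decompose $I_\lambda\lact m$ into summands indexed by generalized characters. Let $y_\lambda$ be the sum of those summands whose character is $\lambda$-extremal.

\emph{Step 1: reduction to the objects $y_\lambda$.} The category $\M$ is Krull--Schmidt. Let $y$ be an indecomposable summand of $V\lact m$, with $|V|\le n$. Let $\chi_y$ be the composite $Z_\gamma\to\End(y)\to\End(y)/\mathrm{rad}=\kk$. Consider the $\T_\gamma$-module
\[
\cS(W)=\M(y,W\lact m)/\mathrm{rad}(y,W\lact m).
\]
Its value at $W$ is non-zero exactly when $y$ is a summand of $W\lact m$. The inner loops from $\fa$ kill it, and the outer loops act by $\chi_y$. By Lemma \ref{lem:minimal}, $y$ is a summand of $y_\lambda$ for some reduced $\lambda$ with $|\bar\lambda|\le n$.

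Closure is cyclic: a morphism of $\M$ can be slid around the core. So the closure of a morphism is the sum of the closures of its diagonal blocks, and each block can be viewed as a morphism $y_\lambda\to X\lact y_\lambda$. Therefore
\begin{equation}\label{eq:step1}
\dim\ell_n(X)\le\sum_{\lambda\text{ reduced},\ |\bar\lambda|\le n}\dim\M(y_\lambda,X\lact y_\lambda).
\end{equation}

\emph{Step 2: a bound for each term.} Write $X\{\xi\}$ for the sum of the weight spaces $X[\nu]$ with $\bar\nu=\xi$. We claim that for each reduced $\lambda$ there is a list $\xi_1,\dots,\xi_s$ such that
\begin{equation}\label{eq:step2}
\dim\M(y_\lambda,X\lact y_\lambda)\le\sum_{j=1}^s\dim X\{\xi_j\}\qquad\text{for all }X,
\end{equation}
where $s$ is bounded independently of $\lambda$.

By Proposition \ref{prop:qmm}, we may choose $\iota$ and $V_0$ as in \eqref{eq:iota}. Put $V_1=V_0^*\otimes I_\lambda^*$, $V_2=X$ and $V_3=I_\lambda$. Combining \eqref{eq:bend}, \eqref{eq:iota} and duality, we get a surjection
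\[
\T_\gamma(\unit,V_1\otimes V_2\otimes V_3)\longrightarrow\M(m,(I_\lambda^*\otimes X\otimes I_\lambda)\lact m)\cong\M(I_\lambda\lact m,X\lact I_\lambda\lact m),
\]
and it kills $\fa\T_\gamma(\unit,V_1\otimes V_2\otimes V_3)$. The first action of Lemma \ref{lem:mult} becomes postcomposition with $z_{X\lact I_\lambda\lact m}$. By naturality, this equals precomposition with $z_{I_\lambda\lact m}$. The second action becomes postcomposition with $1_X\lact z_{I_\lambda\lact m}$. Thus $\M(y_\lambda,X\lact y_\lambda)$ is the sum of the joint generalized eigenspaces for which $\chi$ and $\chi'$ are both $\lambda$-extremal.

Consider a term $(i,\nu_1,\nu_2,\nu_3)$ of Lemma \ref{lem:mult} that contributes to these eigenspaces, and put $\omega=\omega_\lambda$. Since $\bar\nu_1+\bar\nu_2+\bar\nu_3=0$, the roots of $\chi(\Pi_{I_\omega})$ and of $\chi'(\Pi_{I_\omega})$ are respectively
\[
q^{-4(\bar\mu,\nu_1)}\mu(u_i^2)\qquad\text{and}\qquad q^{4(\bar\mu,\nu_3)}\mu(u_i^2),
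\]
where $\mu$ runs over the weights of $I_\omega$. Only finitely many numbers $\mu(u_i^2)$ occur, and $q$ is not a root of unity. Extremality therefore gives weights $\mu,\mu'$ of $I_\omega$ for which both $(\bar\mu,-\nu_1)$ and $(\bar\mu',\nu_3)$ lie within a bounded distance of $(\omega,\lambda)$.

Now $\nu_3$ is a weight of $I_\lambda$, and $-\nu_1$ is a weight of $I_\lambda$ plus a weight of the fixed object $V_0$. By Lemma \ref{lem:weights}, there are boundedly many such triples $(i,\nu_1,\nu_3)$, counted with multiplicity. They do not depend on $X$. Each contributes at most $\dim X\{-\bar\nu_1-\bar\nu_3\}$, which proves \eqref{eq:step2}.

\emph{Step 3: summation over $X$.} Let $\kk[G]_n$ be the span of the classical matrix coefficients of degree at most $n$, with $T$ acting by right translation. By the Peter--Weyl theorem,
\[
\sum_{|X|\le n}\dim X\cdot\dim X\{\xi\}=|\Gamma|\dim\kk[G]_n\{\xi\}.
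\]
For each $\nu\in\Lambda^\gamma$ with $|\nu|\le n$, choose a non-zero element of $\kk[G]_n$ of weight $\nu$. Since $\kk[G]$ is a domain, multiplication by it embeds $\kk[G]_n\{\xi\}$ in $\kk[G]_{2n}\{\xi+\nu\}$. These targets are linearly independent, and there are at least $n^r/C$ of them. Hence
\[
\dim\kk[G]_n\{\xi\}\le Cn^{-r}D(2n)\le Cn^{\dim G-r},
\]
uniformly in $\xi$. The sum in \eqref{eq:step1} has at most $Cn^r$ terms, so \eqref{eq:step2} completes the proof.
\end{proof}

\section{Finiteness and holonomicity}

We now combine the two growth estimates, and then prove the converse in Theorem \ref{thm:criterion}.

\subsection{From growth to finite length}\label{subsec:proofs}

\begin{thm}\label{thm:growth}
Let $(N,L)$ and $g$ be as in Theorem \ref{thm:holonomic}. Then $S(N,L)$ has growth at most $g\dim G$.
\end{thm}
\begin{proof}
Let $k$ be the number of components of $\partial N$, and let $l$ be the number of components of $L$. Since $N$ is connected and has boundary, it can be built from a tubular neighbourhood of $L$ without 3-handles. So $N$ is obtained by attaching $s$ two-handles to a connected handlebody $H$, of some genus $h$.

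The handlebody consists of a ball, $h-l$ ordinary 1-handles, and $l$ solid tori around the components of $L$. Each solid torus is attached to the ball along a disk. We may isotope the gates off the 2-handles and onto the boundary of the ball. Comparing Euler characteristics gives
\begin{equation}\label{eq:euler}
1-h+s=\chi(N)=\tfrac12\chi(\partial N)=k-g.
\end{equation}

Consider the following disks in $H$: the gates, the cocores of the ordinary handles, the attaching disks of the solid tori, and one meridian disk in each solid torus. Let $S_n\subset S(H,L)$ be spanned by the stated skeins satisfying two conditions. First, on each disk, the tensor product of the colours of the bulk strands has degree at most $n$. Second, each defect is labelled by its generator where it crosses its meridian disk. This filtration is exhaustive by the definition of a generator. It is admissible because a fixed curve meets each disk a fixed number of times.

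On each disk other than the meridian disks, fuse the strands into one strand with a simple colour. Denote these colours by $V_1,\dots,V_k$ on the gates, $Y_1,\dots,Y_{h-l}$ on the cocores, and $X_1,\dots,X_l$ on the attaching disks. The part of the skein in the $i$th solid torus lies in $\ell_n(X_i)$. The part in the ball lies in a space isomorphic to
\[
\Hom_\A\Big(\unit,\ \bigotimes_a V_a\otimes\bigotimes_j(Y_j\otimes Y_j^*)\otimes\bigotimes_i X_i\Big).
\]
Multiply the dimension of this space by $\dim V_1$ and sum over $V_1$. The result is at most the product of the dimensions of the other tensor factors. Taking into account the states at the remaining gates, we obtain
\[
\dim S_n\le\big(|\Gamma|D(n)\big)^{k-1+h-l}\prod_{i=1}^l\Big(\sum_{|X_i|\le n}\dim X_i\cdot\dim\ell_n(X_i)\Big)\le Cn^{(k-1+h)\dim G},
\]
by \eqref{eq:D} and Proposition \ref{prop:torus}.

Now attach the 2-handles one at a time. Every component of the complement of the attaching curves in $\partial H$ contains a gate, so Proposition \ref{prop:handle} applies at each stage. The final exponent is $(k-1+h-s)\dim G$, which equals $g\dim G$ by \eqref{eq:euler}.
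\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:holonomic}]
The surface $\Sigma_N$ has $2g$ bands, so (1) follows from Proposition \ref{prop:bernstein} and \eqref{eq:D}.

For (2), take the filtration of $S=S(N,L)$ given by Theorem \ref{thm:growth}. The space $A^j$ is spanned by products of one stated arc along each band. So $A^jS_n\subset S_{n+C_0j}$ for some constant $C_0\geq1$.

Let $P$ be a non-zero equivariant subquotient of $S$, with the induced filtration, and choose $n_0$ with $P_{n_0}\ne0$. Proposition \ref{prop:bernstein} gives $\dim P_{n_0+C_0Cn}\ge D(n)^g$. Hence
\[
\liminf_{n\to\infty}\frac{\dim P_n}{n^{g\dim G}}\ge c_0
\]
for a constant $c_0>0$ that does not depend on $P$. Dimensions add along a chain of submodules, and $\dim S_n\le Cn^{g\dim G}$. So $S$ has length at most $C/c_0$ as an equivariant module.

In particular, the chain $AS_n$ stabilizes, and $S$ is finitely generated. Its Gelfand--Kirillov dimension is at most $g\dim G$ by the growth bound, and equality holds by (1) when $S\ne0$.

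For (3), the invariant subalgebra $A^{\mathrm{inv}}$ is the skein algebra of $\Sigma_N$. It acts on $S^{\mathrm{inv}}=\sk(N,L)$ through its surjection onto the skein algebra of $\partial N$. If $P\subset S^{\mathrm{inv}}$ is a submodule, then $(AP)^{\mathrm{inv}}=A^{\mathrm{inv}}P=P$ by semisimplicity. So $P\mapsto AP$ embeds the poset of submodules of $\sk(N,L)$ in the poset of equivariant submodules of $S$.
\end{proof}

\begin{rem}\label{rem:lattice}
For generic $q$, holonomicity is phrased in \cite{JR,CJR} through the support at $q=1$ of a lattice. Take the lattice generated, over the local ring at $q=1$, by finitely many generators of $S$. Reducing a finitely generated torsion-free module at $q=1$ preserves its rank. So our growth bound passes to the reduction of the lattice, whose support therefore has dimension at most $g\dim G$. This is half the dimension of $G^{2g}$, as required in \cite{JR}.
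\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:criterion}, $(1)\Rightarrow(2)\Rightarrow(3)$]
The moment map is finite by Proposition \ref{prop:qmm}. We may assume that $M$ is connected. Let $N$ be the complement of an open ball disjoint from $L$. Then $g=0$, so $S(N,L)$ is finite dimensional by Theorem \ref{thm:growth}. Its direct summand $\sk(N,L)$ surjects onto $\sk(M,L)$. This argument allows different labels on different components. Statement (3) is a special case of (2).
\end{proof}

\subsection{The converse}\label{subsec:converse}

We use the following facts about polynomial identity rings \cite[13.1.13 and 13.10.3]{MR}. A ring that is finitely generated as a right module over a commutative subring satisfies a polynomial identity. A finitely generated $\kk$-algebra satisfying a polynomial identity is a Jacobson ring, and its simple modules are finite dimensional.

\begin{proof}[Proof of Theorem \ref{thm:criterion}, $(3)\Rightarrow(1)$]
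Let $\mathcal C$ be the skein category of $\mathbb S^2$ with two oppositely oriented defect points. The skein module in (3) is $\mathrm{HH}_0(\mathcal C)$, by \cite[Corollary 3.10]{CJR}. Let $\underline V$ be the object with both defects labelled $m$ and with one further point labelled $V$. Every object of $\mathcal C$ is a retract of some $\underline V$. Put $B_V=\End_{\mathcal C}(\underline V)$. Meridians around the first defect give a homomorphism $Z\to B_V$.

We claim that $B_V$ is a finitely generated right $Z$-module. Apply \eqref{eq:iota} near each of the two defect lines. This shows that $B_V$ is spanned by skeins with a single coupon $\iota$ on each line. The rest of such a skein lies in a thickened annulus and has four fixed legs. Slide these legs to the top, without crossing the bottom edge of the wall around the first line. This exhibits $B_V$ as a quotient of the $Z$-module $\T(\unit,V')$, for some $V'$. The claim follows from Lemma \ref{lem:free}(2).

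Thus each $B_V$ is a finitely generated right Noetherian algebra satisfying a polynomial identity. Its simple modules are finite dimensional. Its Jacobson radical equals its prime radical, and is therefore nilpotent.

Each simple $B_\unit$-module extends to a simple $\mathcal C$-module. The value of this extension at $\underline V$ is zero or a simple $B_V$-module, so it is finite dimensional. Taking traces therefore gives a linear functional on $\mathrm{HH}_0(\mathcal C)$. Functionals coming from non-isomorphic simple $B_\unit$-modules are linearly independent, already on $B_\unit$.

By (3), $B_\unit$ has only finitely many simple modules, so its quotient by the radical is finite dimensional. The radical is nilpotent and its powers are finitely generated. Hence $B_\unit$ is finite dimensional.

The algebra $B_\unit$ acts on the skein module of a ball with a defect diameter whose ends are labelled $m$. This skein module is $\End(m)$. Coupons on one defect line give a map $\End(m)\to B_\unit$, through which $\End(m)$ acts by its regular representation. So the map is injective, and $\End(m)$ is finite dimensional.

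Therefore $\fa=\{z\in Z:z_m=0\}$ has finite codimension. By \eqref{eq:iota} and \eqref{eq:bend}, the space $\M(m,V\lact m)$ is a quotient of $\T(\unit,V_0^*\otimes V)/\fa\T(\unit,V_0^*\otimes V)$. This is finite dimensional by Lemma \ref{lem:free}(2). Since $m$ is a generator, duality shows that $\M$ is Hom-finite.
\end{proof}

\section{Examples}

\subsection{Quantum symmetric pairs}\label{subsec:QSP}

Let $\mathcal U_{\mathbf c,\mathbf s}\mathfrak g^\theta\subset U$ be the coideal subalgebra of a quantum symmetric pair. Its universal $K$-matrix \cite{BK} makes its finite dimensional modules a braided module category over $\A$ \cite[Corollary 3.18]{Kol}. Here $\Gamma$ is trivial for inner pairs and has order two for outer pairs. We use a balancing as in \cite[\S2]{CJR}.

As in \cite[\S5]{CJR}, the associated defect is generated by the trivial module: it consists of the direct summands of restrictions of objects of $\A$. Its morphisms are linear maps between finite dimensional vector spaces, so it is Hom-finite. Theorem \ref{thm:QSP} now follows from Theorem \ref{thm:criterion}. The same proof applies with the trivial module replaced by any finite dimensional module, semisimple or not.

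\subsection{Prescribed meridians}

The following consequence does not mention defects.

\begin{cor}\label{cor:meridians}
Let $L$ be a link with $l$ components in a closed oriented 3-manifold $M$. Let $\fa_1,\dots,\fa_l\subset Z$ be ideals of finite codimension, where $\fa_i$ acts on the skein module of the exterior of $L$ by meridians of the $i$th component. If $q$ is not a root of unity, then
\[
\sk_\A(M\setminus L)\Big/\sum_i\fa_i\sk_\A(M\setminus L)
\]
is finite dimensional.
\end{cor}
\begin{proof}
The category $\T$ is a defect through its outer boundary, with generator $\unit$. Labelling a component by $\T$ amounts to removing that component. Let $\M_i$ be the quotient of $\T$ by the inner loops from $\fa_i$. It is Hom-finite by \eqref{eq:bend} and Lemma \ref{lem:free}(2). The displayed space is the defect skein module with labels $\M_i$, so Theorem \ref{thm:criterion} applies.
\end{proof}

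For the Kauffman bracket, one of the defining relations of the $(\SL_2,T)$-defect skein module sets each meridian equal to $t+t^{-1}$. That module is thus a quotient of the space in Corollary \ref{cor:meridians}. So \cite[Theorem 1]{CJR} holds for every $t\in\kk^\times$ and every $q$ that is not a root of unity.

\subsection{The hypotheses}\label{subsec:sharp}

None of the three standing hypotheses in Theorem \ref{thm:criterion} can simply be dropped.

First, some condition on $q$ is needed, even without defects. At $q^{1/2}=-1$, the Kauffman bracket skein module of $\mathbb S^2\times\mathbb S^1$ surjects onto the functions on its character variety \cite{Bul}. That variety is an affine line.

Second, a generator is needed. The direct sum of infinitely many copies of $\A$ is Hom-finite, but it gives an infinite dimensional skein module for the unknot in $\mathbb S^3$.

Third, the converse needs a condition on the moment map. Let $B$ be the Weyl algebra, and let $\M$ be obtained from $\A$ by tensoring all morphism spaces with $B$. This defect is not Hom-finite. However, each component labelled by it contributes a tensor factor $B/[B,B]=0$, so all of its skein modules are finite dimensional.

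\end{document}
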